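# Piecewise hyperbolic maps in any dimension: resonances and stability without bunching, and the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demers and Liverani proved quasi-compactness and spectral stability for piecewise hyperbolic surface maps. We prove both in every dimension, for piecewise $C^{1+\alpha}$ maps, with no bunching condition and no regularity assumption on invariant foliations. We also show that their bound $\lambda^{-1/2}$ for the essential spectral radius cannot be improved in general.

## 1. Introduction

### 1.1 Previous results

Demers and Liverani [DL] treated invertible piecewise $C^2$ hyperbolic surface maps. They obtained quasi-compactness of the transfer operator, physical measures, Ruelle resonances, and stability under deterministic perturbations, noise and holes. For rates $\lambda^{\pm1}$ and subexponential complexity, their bound on the essential spectral radius is $\lambda^{-1/2}$. They asked whether this bound is real or an artifact [DL, Remark 5.9]. The method has since been developed for planar billiards; see [DL2].

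In higher dimension, the best general results I know are the following.

* Chernov [C] proved finiteness of SRB measures for injective piecewise $C^2$ maps, with exponential mixing and the central limit theorem in the mixing case. His method does not give resonances or spectral stability.
* Baladi and Gouëzel bounded the essential spectral radius assuming either a smooth invariant foliation [BG1] or a **bunching condition** [BG2]. The condition is $\lambda_s^\alpha\Lambda_u/\lambda_u<1$, or its time reverse. Here $\lambda_s$ is the weakest contraction and $\lambda_u,\Lambda_u$ are the extreme expansions. Their bound involves the Jacobian and both forward and backward complexity. For volume-preserving maps with rates $\lambda^{\pm1}$, the bound of [BG2] is at best $\lambda^{-1/3}$.
* Baladi [B1, B2] introduced spaces intended for the general case and proved a multiplier theorem for them. Their application to piecewise hyperbolic maps is still stated as a goal in [BC].

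### 1.2 Setting

Let $M$ be a smooth Riemannian manifold without boundary, of dimension $d_u+d_s$, with volume $m$. Let $0<\alpha\le1$. Let $O_i$ be finitely many disjoint, relatively compact open sets, and put $X=\bigcup\overline{O_i}$. The map $T:\bigcup O_i\to X$ agrees on $O_i$ with a $C^{1+\alpha}$ diffeomorphism $T_i$ defined near $\overline{O_i}$.

Let $\mathcal C^u,\mathcal C^s\subset TM$ be closed cone fields meeting only in the zero section. At each point their interiors contain, apart from $0$, subspaces of dimensions $d_u$ and $d_s$ respectively. For some $\lambda>1>\nu$ and all $z\in\overline{O_i}$, we assume:

* $DT_i(z)$ maps nonzero vectors of $\mathcal C^u$ into its interior and expands them by at least $\lambda$;
* $DT_i(z)^{-1}$ maps nonzero vectors of $\mathcal C^s$ into its interior and expands them by at least $1/\nu$.

We study the operator
$$L\varphi=\sum_i 1_{D_i}\,g_i\;\varphi\circ F_i$$
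in two cases. In case (U) it is the Koopman operator. In case (S) we assume that $T$ is injective, and $L$ is the transfer operator.

| | $D_i$ | $F_i$ | $g_i$ | $\mathcal C,\ \mathcal C'$ | $a$ | $\Lambda,\ \kappa$ |
|---|---|---|---|---|---|---|
| (U) | $O_i$ | $T_i$ | $1$ | $\mathcal C^u,\ \mathcal C^s$ | $d_u$ | $\lambda,\ \nu$ |
| (S) | $TO_i$ | $T_i^{-1}$ | $\lvert\det DF_i\rvert$ | $\mathcal C^s,\ \mathcal C^u$ | $d_s$ | $1/\nu,\ 1/\lambda$ |

A *wall* is a compact set $\Sigma$ on which some $h\in C^1_c(M)$ vanishes, where $dh$ has norm at least $1$ on every $a$-plane contained in $\mathcal C$ over a neighbourhood of $\Sigma$. A compact piece of $C^1$ hypersurface tangent to no such plane is a finite union of walls.

**Transversality assumption.** Each $\partial D_i$ is covered by finitely many walls.

For a word $w=i_1\dots i_n$, let $F_w=F_{i_n}\circ\dots\circ F_{i_1}$. Let $g_w$ be the product of the weights along the orbit, and let $D_w$ be the open set of points with itinerary $D_{i_1},\dots,D_{i_n}$. Let $\Lambda_w(z)$ be the least expansion of $DF_w(z)$ on $\mathcal C$.

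The *complexity* $K_n\ge1$ is the least integer such that $\bigcup_{|w|=n}\partial D_w$ is covered, near any point, by $K_n$ walls. Put $K=\liminf K_n^{1/n}$. Fix
$$t>0,\qquad s>0,\qquad r:=t+s<\alpha,$$
and define
$$\Theta_n(u)=K_n^u\max_{|w|=n}\sup_{D_w}g_w\Lambda_w^{-u},\qquad \tau=\liminf_{n\to\infty}\max\{\Theta_n(t),\Theta_n(r),\kappa^{ns}\}^{1/n}.$$

In case (U), the single condition $K<\lambda$ gives
$$\tau\le\max\{(K/\lambda)^t,\ \nu^s\}<1.\tag{1}$$

Case (S) contains the setting of [DL], with the boundary of the phase space counted as singular. There $g_w\Lambda_w^{-u}\le C(\lambda\mu^{1-u})^{-n}$, where $\mu$ is the strongest contraction. So their condition (P1), with $\alpha_0<1$, gives $\tau<1$ for $t=1-\alpha_0$.

### 1.3 Results

Write $c_n(\psi,\phi)=\int_X\psi\cdot\phi\circ T^n\,dm$. This equals $\int\psi L^n\phi\,dm$ in case (U) and $\int\phi L^n\psi\,dm$ in case (S).

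**Theorem A.** *In either case, suppose $\tau<1$. There are an integer $n_0$ and a Banach space $\mathcal B$ of distributions near $X$, containing $C^\alpha$ and stable under multiplication by $C^\alpha$, with the following properties.*

1. *For $n\ge n_0$, the operator $L^n$ is bounded on $\mathcal B$, with spectral radius $1$ and essential spectral radius at most $\tau^n$. For each $\rho\in(\tau,1)$ there is a finite-rank operator $J$ with $\|L^n-J^n\|\le C\rho^n$ for $n\ge n_0$.*
2. *Call $\zeta$ a resonance if $|\zeta|>\tau$ and some nonzero $\varphi\in\mathcal B$ satisfies $L^n\varphi=\zeta^n\varphi$ for all $n\ge n_0$. For $\psi,\phi\in C^\alpha$, the series $\sum c_n(\psi,\phi)z^n$ extends meromorphically to $|z|<1/\tau$. The poles that occur, even for smooth observables, are exactly the inverses of the resonances.*
3. *Modulo null sets, $X$ splits into sets $X_1,\dots,X_q$ permuted by $T$. The resonances of modulus one are the eigenvalues of this permutation. Let $p$ be its order. Then $m$-almost every point of $X_i$ is generic, under $T^p$, for a $T^p$-invariant probability $\mu_i$ that gives no mass to the singularities.*
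4. *Each $(T^p,\mu_i)$ mixes exponentially on $C^\alpha$, and $\sum\mu_i(\psi\cdot\phi\circ T^n)z^n$ is meromorphic in $|z|<1/\tau$. If $q=1$, the central limit theorem holds on $C^\alpha$, possibly with zero variance.*

To define perturbations, call a set of walls *uniform* if the functions $h$ range over a compact subset of $C^1$ and the neighbourhoods have a common radius. Fix a uniform set containing the walls of $L$, and a large constant $A$. An *$\varepsilon$-perturbation* of $L$ is an operator given by data $(\tilde D_i,\tilde F_i,\tilde g_i)$ such that:

* On a fixed neighbourhood of $\overline{D_i}$, the map $\tilde F_i$ is $\varepsilon$-close to $F_i$ in $C^1$ and $|\tilde g_i-g_i|\le\varepsilon$. The $C^{1+\alpha}$ norm of $\tilde F_i$ and the $C^\alpha$ norm of $\tilde g_i$ are at most $A$.
* The $\tilde D_i$ are disjoint and open, and $\tilde D_i$ lies in the $\varepsilon$-neighbourhood of $D_i$.
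* There are at most $A$ walls from the fixed set whose union contains every $\partial\tilde D_i$ and whose $\varepsilon$-neighbourhood contains every $D_i\triangle\tilde D_i$.

Let $L_\varepsilon$ be an $\varepsilon$-perturbation, or the average of a measurable family of them. This includes perturbed maps with moving singularities, i.i.d. random maps, and small or thin holes bounded by walls.

A perturbation can create new itineraries, so we count them as well. Define $D_w^*$ like $D_w$, but using the closures $\overline{D_i}$. Put
$$K_n^*=\max_z\#\{w:|w|<n,\ z\in D_w^*\}.$$
Define $K^*,\Theta_n^*,\tau^*$ as above, using $K_n^*$ and $D_w^*$. These depend only on the unperturbed branches, and $\tau\le\tau^*$.

**Theorem B.** *Suppose $\tau^*<\rho<1$ and no resonance has modulus $\rho$. For small $\varepsilon$ there are finite-rank operators $J_\varepsilon$ with*
$$\|L_\varepsilon^n-J_\varepsilon^n\|\le C\rho^n\qquad(n\ge n_0),$$
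*where $C$ is independent of $\varepsilon$. As $\varepsilon\to0$, their nonzero eigenvalues converge, with multiplicity, to the resonances of modulus greater than $\rho$.*

*Suppose also that $q=1$, and define $c_n^\varepsilon$ using $L_\varepsilon$. Then $\mu_\varepsilon(\phi)=\lim_n c_n^\varepsilon(1,\phi)/c_n^\varepsilon(1,1)$ exists, and for every $s'<s$,*
$$|\mu_\varepsilon(\phi)-\mu_1(\phi)|\le C_{s'}\,\varepsilon^{s'}\|\phi\|_{C^\alpha}.$$

Here $\mu_\varepsilon$ is the limit law of a Lebesgue-random orbit, conditioned on survival if there is a hole. In case (U) with $K^*<\lambda$, every exponent $s'<\alpha$ is obtained.

For an example, take any $C^{1+\alpha}$ Anosov diffeomorphism and a nonperiodic point $z_0$. On a small box around $z_0$ bounded by walls, replace the map by a nearby branch whose image of $z_0$ never returns to $z_0$. Return times to the box diverge as it shrinks, so $K^*\to1$ and both theorems apply. Bunching fails in both time directions if, for instance, the diffeomorphism is close to an automorphism of $\mathbb T^4$ with eigenvalues $\lambda^{\pm1},\lambda^{\pm3}$.

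For $\alpha=1$, $K=1$ and $\nu=1/\lambda$, inequality (1) gives meromorphic continuation to $|z|<\sqrt\lambda$ in every dimension. This is optimal, even for analytic observables.

**Theorem C.**

1. *Let $\lambda>1$ be an eigenvalue of a matrix in $SL_2(\mathbb Z)$, and let $\eta\in(0,1)$ be rational. There is a mixing, volume-preserving, noninvertible piecewise affine map in dimension three, of type (U), with $K=1$ and weakest rates $\lambda^{\pm1}$, for which the following holds. For some trigonometric observables, $\sum c_nz^n$ is not meromorphic in any centred disc of radius greater than $\sqrt\lambda/(1-\eta)$.*
2. *For odd $N\ge3$ there is an almost everywhere bijective piecewise affine map of two squares, with weakest rates $N^{\pm1}$, for which the same holds with radius $\sqrt{N+1}$. Inside the squares, the discontinuities of its inverse are transverse to the stable direction.*

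In the second example, the transfer operator has essential spectral radius at least $(N+1)^{-1/2}$ on *every* Banach space on which it acts, provided the space contains the smooth functions and pairs continuously with them. In this sense the bound of [DL] is real already on surfaces.

**What is new.** The new results are the spectral theorem without bunching, the bound (1), spectral stability in this generality, and sharpness. Note that (1) involves neither the Jacobian nor backward complexity. For injective $C^2$ maps of type (U), the existence, mixing and central limit theorem for the $\mu_i$ are essentially in [C]. I do not treat unbounded derivatives, or the round holes and place-dependent noise that [DL] allows on surfaces.

**Method.** Integrating over admissible leaves and comparing nearby leaves comes from [GL, DL]. We test only against indicators of dyadic cubes. A cut leaf of any shape can be decomposed into cubes, at a cost measured by a version of Chernov's boundary function [C]. Such decompositions are used for expanding maps in [AS], and leafwise Besov norms appear in [B1]. The use of both time directions follows [BG2].

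## 2. Geometry

Constants $C,c>0$ depend only on the fixed data. Constants $C_n$ may also depend on $n$. They never depend on the perturbation, the leaf or the function.

### Blocks

A *block* of length $n$ is a product $V=L_1\cdots L_n$ of $\varepsilon$-perturbations with $\varepsilon\le\varepsilon_n$. In particular, $L^n$ is a block. We write
$$V\varphi=\sum_{|w|=n}1_{D_w}g_w\,\varphi\circ F_w,\qquad S_V=\bigcup_w\partial D_w,$$
using the same letters for the data of any block. The sets $D_w^*$ always refer to $L$. For $\varepsilon_n$ small, the following hold.

**(B1)** On a fixed neighbourhood of $D_w^*$, which contains $D_w$ with a fixed margin, the $C^{1+\alpha}$ norms of $F_w^{\pm1}$ and the $C^\alpha$ norms of $g_w^{\pm1}$ are at most $C_n$. The cone conditions hold there with rates $\Lambda^n/2$ and $2\kappa^n$.

**(B2)** The set $S_V$ is covered by $C_n$ walls from a uniform set depending only on $n$. In any ball of radius $1/C_n$, at most $K_V$ of them are needed. We can take $K_V=K_n$ for $L^n$, and $K_V=AK_n^*$ in general.

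Statement (B1) follows from compactness. For (B2), a point of $\partial D_w$ is sent by some proper prefix $w'$ of $w$ to the boundary of the next domain. By cone invariance, the preimage of a wall is a wall, defined by a cutoff of $2h\circ F_{w'}$. Near a given $z$, only prefixes with $z\in D_{w'}^*$ contribute when $\varepsilon_n$ is small. Now take a finite cover and a Lebesgue number.

Put $\Theta_V(u)=K_V^u\max_w\sup_{D_w}g_w\Lambda_w^{-u}$. Then $\Theta_{L^n}=\Theta_n$. For every block, $\Theta_V\le C\Theta_n^*$ if $\varepsilon_n$ is small.

### Leaves

Cover $X$ by finitely many smooth charts onto open boxes in $\mathbb R^a\times\mathbb R^{\dim M-a}$, each extending beyond its closure. Choose them so that nonzero horizontal and vertical vectors lie in the interiors of $\mathcal C$ and $\mathcal C'$ respectively. Let $\Omega$ be the union of their domains. In these charts, $a$-planes in $\mathcal C$ are graphs of bounded slope.

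A *leaf* $W$ is a graph $\gamma(x)=(x,f(x))$ in one chart, over a closed dyadic cube $Q$ of side $\ell\le1$, such that:

* its nonzero tangent vectors lie in the interior of $\mathcal C$;
* $Df$ has $\alpha$-Hölder constant at most $B$.

The constant $B$ is fixed in Lemma 3. Restrictions to dyadic subcubes and sufficiently small vertical translates of a leaf are leaves. For an open set $G\subset\mathbb R^a$, write $d_G(y)=\operatorname{dist}(y,\partial G)$.

**Lemma 1 (cubes).** *Let $G\subset\mathbb R^a$ be bounded and open. Let $\omega\ge0$ have $\beta$-Hölder constant $H$ on $G$, and let $\delta\le1$ be dyadic. Then $\omega1_G=\sum_P\omega_P1_P$ almost everywhere, where $\omega_P\ge0$ and $P$ runs over closed dyadic cubes in $G$ of side at most $\delta$. For $0<u<\beta$,*
$$\sum_P\omega_P|P|\,\ell(P)^{-u}\le C_{u,\beta}\int_G(\omega+H\delta^\beta)(\delta^{-u}+d_G^{-u}).$$

*Proof.* For a maximal such cube, put $\omega_P=\min_P\omega$. For any other, subtract from $\min_P\omega$ the minimum over its parent.

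Almost every $y\in G$ lies in a unique chain $P_0\supset P_1\supset\cdots$ of these cubes, and $\sum_k\omega_{P_k}=\omega(y)$. Moreover $\ell(P_0)\ge c\min(\delta,d_G(y))$, and $\omega_{P_k}\le CH\delta^\beta2^{-k\beta}$ for $k\ge1$. Hence
$$\sum_k\omega_{P_k}\ell(P_k)^{-u}\le C(\omega(y)+H\delta^\beta)\ell(P_0)^{-u}.$$
Integrate in $y$. ∎

**Lemma 2 (walls).** *Fix a uniform set of walls. For every wall $\Sigma$ in it, every sufficiently small leaf and every $\sigma>0$,*
$$|\{x\in Q:\operatorname{dist}(x,\gamma^{-1}\Sigma)<\sigma\}|\le8\sqrt a\,\sigma\ell^{a-1},$$
$$|\{x\in Q:\operatorname{dist}(\gamma(x),\Sigma)<\sigma\}|\le C'\sigma\ell^{a-1}.$$
*The constant $C'$ depends on the uniform set.*

*Proof.* We may assume that $\sigma\le\ell$ and that the leaf comes within $\ell$ of $\Sigma$. The gradient $\xi$ of $h\circ\gamma$ at the centre of $Q$ satisfies $|\xi|\ge c$. By equicontinuity, the gradient stays within $|\xi|/(2\sqrt a)$ of $\xi$ on $Q$. So one partial derivative has modulus at least $|\xi|/(2\sqrt a)$ throughout $Q$. By Fubini,
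$$|\{|h\circ\gamma|\le\eta\}|\le4\sqrt a\,\eta\,\ell^{a-1}/|\xi|.$$
On the first set in the statement, $|h\circ\gamma|\le2|\xi|\sigma$. On the second, $|h\circ\gamma|\le\|h\|_{C^1}\sigma$. ∎

We next compare tangent planes. Let $F,F'$ be branches of blocks of length $n$, read in the same charts. Suppose $DF(z)$ and $DF'(z')$ send $a$-planes in $\mathcal C$ of slopes $\mathsf p,\mathsf p'$ to planes of slopes $\hat{\mathsf p},\hat{\mathsf p}'$. Then
$$\|\hat{\mathsf p}-\hat{\mathsf p}'\|\le C\kappa^n\|\mathsf p-\mathsf p'\|+C\|DF(z)-DF'(z')\|.\tag{2}$$

To prove this, put $\pi_{\mathsf p}(x,y)=y-\mathsf px$. Transversality of the cones gives
$$|\pi_{\mathsf p}v|\ge c|v|\qquad(v\in\mathcal C'(z)).\tag{3}$$
Write $\pi_{\hat{\mathsf p}'}DF'(z')=\mathsf N\pi_{\mathsf p'}$. Applying this to preimages of vertical vectors and using (3) gives $\|\mathsf N\|\le C\kappa^n$. Also $DF(z)(I,\mathsf p)=(I,\hat{\mathsf p})\mathsf G$ with $\|\mathsf G^{-1}\|\le C$. Now (2) follows from
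$$(\hat{\mathsf p}-\hat{\mathsf p}')\mathsf G=\mathsf N(\mathsf p-\mathsf p')+\pi_{\hat{\mathsf p}'}\big(DF(z)-DF'(z')\big)(I,\mathsf p).$$

**Lemma 3 (images).** *There are $n_0$ and $B$ with the following property. Let $n\ge n_0$, and let $\delta$ be small depending on $n$. Let $F_w$ be a branch of a block of length $n$, and let $W$ be a leaf of side at most $\delta$ within $C\delta$ of $D_w$.*

*Then $F_w(W)$ lies in a chart. In any such chart, $F_w\gamma(x)=(\Phi x,\hat f(\Phi x))$, where*
$$|\Phi x-\Phi x'|\ge\max\{1,\ c\Lambda_w(\gamma x)\}\,|x-x'|.\tag{4}$$
*The graph of $\hat f$ over any closed dyadic cube in $\Phi(\operatorname{int}Q)$ is a leaf.*

*Proof.* For small $\delta$, the derivative of $F_w\circ\gamma$ is as close to constant as we wish. So chords are images of tangent vectors, up to an arbitrarily small relative error. This gives (4) when $n_0$ is large. The tangent condition follows from cone invariance.

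Take $n_0$ so large that also $C\kappa^{n_0}\le1/2$ in (2). For $n_0\le n<2n_0$, inequality (2) gives
$$\|D\hat f(\Phi x)-D\hat f(\Phi x')\|\le(B/2+C_0)|x-x'|^\alpha,$$
with $C_0$ independent of $B$. Take $B=2C_0$ and use (4).

Cut a longer word into words of these lengths. By the remark on chords, each intermediate image is a graph with bounded Lipschitz constant, and horizontal distances increase from one stage to the next. The same estimate therefore preserves $B$ at every stage. ∎

## 3. The space

For a bounded Borel function $\varphi$ on $\Omega$, let
$$W(\varphi)=|Q|^{-1}\int_Q\varphi(x,f(x))\,dx.$$
For leaves over the same cube in the same chart, let
$$d(W,W')=\|f-f'\|_\infty+\|Df-Df'\|_\infty^{1/\alpha}.$$
Only such pairs are compared. Define
$$\|\varphi\|_u=\sup_W\ell^u|W(\varphi)|,\qquad[\varphi]=\sup_{W\ne W'}\ell^r\frac{|W(\varphi)-W'(\varphi)|}{d(W,W')^s},\qquad\|\varphi\|=\|\varphi\|_t+[\varphi].$$
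Let $\mathcal B_0$ consist of the bounded Borel functions of finite norm, modulo those of norm zero. Let $\mathcal B$ be its completion. The weak norm is $\|\cdot\|_r\le\|\cdot\|_t$.

We record two tools. Suppose $G$ lies in the base of a chart, and the graph of $f$ over every closed dyadic cube in $G$ of side at most $1$ is a leaf. Splitting a complex $\omega$ into four nonnegative parts, Lemma 1 with $\delta=1$ gives
$$\Big|\int_G\varphi(y,f(y))\,\omega(y)\,dy\Big|\le C\|\varphi\|_u\|\omega\|_{C^\beta(G)}\int_Gd_G^{-u}\qquad(u<\beta).\tag{5}$$
Also, since $\min(\varepsilon,\sigma)^\alpha\le\varepsilon^s\sigma^{\alpha-s}$,
$$\|\omega\|_\infty\le\varepsilon^\alpha\ \text{ and }\ \|\omega\|_{C^\alpha}\le1\quad\Longrightarrow\quad\|\omega\|_{C^{\alpha-s}}\le C\varepsilon^s.\tag{6}$$
Note that $\alpha-s>t$.

**Lemma 4.**

1. *$C^\alpha\subset\mathcal B_0$, and $\|\chi\varphi\|\le C\|\chi\|_{C^\alpha}\|\varphi\|$.*
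2. *For $\beta>r$ and $\psi$ supported in a fixed compact subset of $\Omega$, the pairing $\langle\varphi,\psi\rangle=\int\varphi\psi\,dm$ is bounded by $C\|\varphi\|_r\|\psi\|_{C^\beta}$. It embeds $\mathcal B$ injectively in $\mathcal D'(\Omega)$.*
3. *The unit ball of $\mathcal B$ is totally bounded for $\|\cdot\|_r$.*

*Proof.* (1) The inclusion is immediate. For $G=\operatorname{int}Q$ we have $\int_Gd_G^{-u}\le C\ell^{a-u}$, so (5) bounds $\|\chi\varphi\|_t$. For two leaves, write the difference of the integrands as
$$(\varphi\circ\gamma-\varphi\circ\gamma')\,\chi\circ\gamma+\varphi\circ\gamma'\,(\chi\circ\gamma-\chi\circ\gamma').$$
Apply Lemma 1 with $u=r$ to the first term. Apply (5) and (6) with $u=t$ to the second.

(2) The bound follows from a partition of unity and (5) on horizontal slices. For injectivity, it suffices to approximate each functional $W$, in the dual norm, by smooth test functions.

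First average the vertical translates of $W$ against a smooth probability density supported in a ball of radius $\eta$. The error is at most $\eta^s\ell^{-r}[\varphi]$. Next insert the factor $\min(1,\operatorname{dist}(x,\partial Q)/\sigma)$ in the integral, with $\sigma$ dyadic. By Lemma 1 on the inner collar of $Q$, with $\delta=\sigma$ and $\beta=1$, the error is at most $C\ell^{-1}\sigma^{1-r}\|\varphi\|_r$. We now have a compactly supported Lipschitz test function. Approximate it by smooth functions in $C^\beta$, where $r<\beta<1$.

(3) Leaves of side less than $\sigma$ contribute at most $\sigma^s\|\varphi\|_t$ to $\|\varphi\|_r$. The others lie over finitely many cubes, and have a finite $\sigma$-net for $d$ by Arzelà–Ascoli. Hence $\|\varphi\|_r\le\sigma^s\|\varphi\|+\max_j|W_j(\varphi)|$ for finitely many leaves $W_j$. ∎

Test functions will be tacitly cut off outside a neighbourhood of $X$.

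## 4. Estimates for one block

Fix $n\ge n_0$. We use the modified distance
$$d_n(W,W')=\|f-f'\|_\infty+b_n\|Df-Df'\|_\infty^{1/\alpha}.$$
The constant $b_n\in(0,1]$ is chosen in Lemma 6, independently of $\delta$. We then choose a small dyadic $\delta$. Leaves of side at most $\delta$ are called *small*.

Let $V$ be a block of length $n$ and $W$ a small leaf. With the notation of Lemma 3, put
$$E_w=\Phi_w(\operatorname{int}Q\cap\gamma^{-1}D_w),\qquad\omega_w\circ\Phi_w=\frac{g_w\circ\gamma}{|\det D\Phi_w|}.$$
Then
$$W(V\varphi)=|Q|^{-1}\sum_w\int_{E_w}\varphi(y,\hat f_w(y))\,\omega_w(y)\,dy.\tag{7}$$
We have $\omega_w\ge1/C_n$ and $\|\omega_w\|_{C^\alpha}\le C_n$, independently of $\delta$. We take $\delta$ so small that the term $H\delta^\alpha$ in Lemma 1 is at most $\inf\omega_w$.

**Lemma 5 (growth).** *For $u\in\{t,r\}$ and $\sigma\le\ell$,*
$$|Q|^{-1}\sum_w\int_{E_w}\omega_w\,d_{E_w}^{-u}\le C\,\Theta_V(u)\,\ell^{-u},\tag{8}$$
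$$|\{y\in\mathbb R^a:\operatorname{dist}(y,\partial E_w)<\sigma\}|\le C_n\sigma\ell^{a-1}.\tag{9}$$
*The constant in (8) is independent of $n$.*

*Proof.* Let $Y=\partial Q\cup\gamma^{-1}S_V$. By (B2) and Lemma 2, its $\sigma$-neighbourhood in $Q$ has measure at most $CK_V\sigma\ell^{a-1}$. Splitting the integral at distance $\ell/K_V$ gives
$$\int_Q\operatorname{dist}(x,Y)^{-u}dx\le CK_V^u\ell^{a-u}.$$
Since $\partial E_w\subset\Phi_w(Y)$, inequality (4) gives $d_{E_w}(\Phi_wx)\ge c\Lambda_w(\gamma x)\operatorname{dist}(x,Y)$. Change variables and use the disjointness of the $D_w$ to get (8).

The same measure bound shows that a $\sigma$-separated subset of $Y$ has at most $C_n(\ell/\sigma)^{a-1}$ points. Since $\Phi_w$ is $C_n$-Lipschitz, (9) follows. ∎

**Lemma 6 (matching).** *Let $V,V'$ be blocks of length $n$, let $W,W'$ be small leaves over $Q$, and let $\varepsilon\le\ell$. Assume one of the following:*

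* *(i) $V=V'$ and $d_n(W,W')=\varepsilon$;*
* *(ii) $W=W'$, $V=L^n$, and $V'$ is a product of $\varepsilon$-perturbations.*

*For each word use the same target chart for both images, and put $G_w=E_w\cap E_w'$. Then, with an error at most $C_n\varepsilon^s\ell^{-r}\|\varphi\|_t$, the difference $W(V\varphi)-W'(V'\varphi)$ equals*
$$|Q|^{-1}\sum_w\int_{G_w}\big(\varphi(y,\hat f_w(y))-\varphi(y,\hat f_w'(y))\big)\,\omega_w(y)\,dy.\tag{10}$$
*On $G_w$ we have $\omega_w\le2\omega_w'$. Over any dyadic cube in $G_w$, the two image leaves have $d_n$-distance at most $C\kappa^n\varepsilon$ in case (i), and at most $C_n\varepsilon$ in case (ii).*

*Proof.* Fix a word for which $E_w$ or $E_w'$ is nonempty, and drop it from the notation. Both leaves lie in the neighbourhood in (B1), which is all that the proof of Lemma 3 needs.

*Distance between the images.* We have $|\Phi-\Phi'|\le C_n\varepsilon$ on $Q$. Let $y=\Phi x=\Phi'x'$, $z=\gamma x$ and $z'=\gamma'x'$. By (4), $|x-x'|+|z-z'|\le C_n\varepsilon$. Therefore $|\hat f(y)-\hat f'(y)|\le C_n\varepsilon$.

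In case (i) we improve this bound. The vector $F(z')-F(z)=(0,\hat f'(y)-\hat f(y))$ is vertical. Its preimage $v$ under $DF(z)$ lies in $\mathcal C'$, and
$$|\hat f'(y)-\hat f(y)|\le C\kappa^n|v|,\qquad|v-(z'-z)|\le C_n\varepsilon^{1+\alpha}.$$
For $\mathsf p=Df(x)$ we have $|\pi_{\mathsf p}(z'-z)|\le\varepsilon+B|x-x'|^{1+\alpha}$. For small $\delta$, inequality (3) now gives $|v|\le C\varepsilon$. Hence $|\hat f-\hat f'|\le C\kappa^n\varepsilon$.

By (2), still in case (i),
$$\|D\hat f(y)-D\hat f'(y)\|\le C\kappa^n(\varepsilon/b_n)^\alpha+C_n\varepsilon^\alpha,$$
where $C_n$ is independent of $b_n$ and $\delta$. Choose $b_n$ with $C_nb_n^\alpha\le\kappa^n$. The derivative term of $d_n$ is then at most $C\kappa^{n/\alpha}\varepsilon\le C\kappa^n\varepsilon$. In case (ii), we have $\|DF-DF'\|\le C_n\varepsilon^\alpha$, and (2) gives the stated bound.

*Densities.* In both cases $|\omega-\omega'|\le C_n\varepsilon^\alpha$ on $G$. So $\omega\le2\omega'$ for small $\delta$. Since $\partial G\subset\partial E\cup\partial E'$ and $|G|\le C_n\ell^a$, inequality (9) gives $\int_Gd_G^{-t}\le C_n\ell^{a-t}$. By (5) and (6), replacing $\omega'$ by $\omega$ on $G$ changes $W'(V'\varphi)$ by at most $C_n\varepsilon^s\ell^{-t}\|\varphi\|_t$.

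*Unmatched parts.* Suppose $\Phi x\in E\setminus E'$ and $\operatorname{dist}(x,\partial Q)>C_n\varepsilon$. By (4), the open set $\Phi'(\operatorname{int}Q)$ contains the ball of radius $\operatorname{dist}(x,\partial Q)$ about $\Phi'x$. Thus $\Phi x=\Phi'x'$ for some $x'$, and we have $z\in D_w$, $z'\notin D_w'$ and $|z-z'|\le C_n\varepsilon$.

Consider the first step at which the orbit of $z'$ misses its prescribed domain. At that step the orbit of $z$ is within $C_n\varepsilon$ of the boundary of its own domain, or of the symmetric difference of the two domains. In either event it is within $C_n\varepsilon$ of a wall of one of the two factors. Pulling back, $z$ is within $C_n\varepsilon$ of one of $C_n$ uniform walls. Lemma 2 gives
$$|E\setminus E'|\le C_n\varepsilon\ell^{a-1}.$$

The open set $U=E\setminus\overline{E'}$ differs from $E\setminus E'$ by a null set. Split it at $d_U=\varepsilon$ and use (9) for $E$ and $E'$. This gives
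$$|Q|^{-1}\int_Ud_U^{-t}\le C_n\varepsilon^{1-t}\ell^{-1}\le C_n\varepsilon^s\ell^{-r},$$
because $\varepsilon\le\ell$ and $r<1$. By (5), the contribution of $U$ is within the stated error. The set $E'\setminus E$ is treated symmetrically. ∎

Put
$$\Delta\varphi(W)=\sup_{W'\neq W}\frac{|W(\varphi)-W'(\varphi)|}{d_n(W,W')^s}.$$
A large leaf is an average of leaves of side $\delta$. So, up to factors $C_n$, all our norms can be computed on small leaves, and $[\varphi]$ is comparable to $\sup_{\ell\le\delta}\ell^r\Delta\varphi(W)$.

**Proposition 7.** *There is a constant $C_*$, independent of $n$, with the following properties. Let $R\ge0$, and let $\chi\ge0$ be bounded and Borel. Inequalities involving $W$ are understood to hold for all small leaves.*

*(a) If $u\in\{t,r\}$ and $|W(\varphi)|\le R\ell^{-u}+W(\chi)$, then*
$$|W(V\varphi)|\le C_*R\big(\Theta_V(u)\ell^{-u}+\delta^{-u}W(V1)\big)+W(V\chi).$$

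*(b) If $\Delta\varphi(W)\le R\ell^{-r}+W(\chi)$, then*
$$\Delta(V\varphi)(W)\le C_*\kappa^{ns}\Big\{C_*R\big(\Theta_V(r)\ell^{-r}+\delta^{-r}W(V1)\big)+W(V\chi)\Big\}+C_n\|\varphi\|_t\,\ell^{-r}.$$

*(c) The block $V$ has norm at most $C_n$ for each of $\|\cdot\|_t$, $\|\cdot\|_r$ and $\|\cdot\|$. If its factors are $\varepsilon$-perturbations, then*
$$\|(V-L^n)\varphi\|_r\le C_n\varepsilon^s\|\varphi\|.$$

*Proof.* (a) Decompose each $\omega_w1_{E_w}$ in (7) by Lemma 1, and apply the hypothesis on each cube. The coefficients are nonnegative, so the terms containing $\chi$ add up to exactly $W(V\chi)$. The remaining terms are bounded by Lemma 1, inequality (8), and the identity $|Q|^{-1}\sum_w\int_{E_w}\omega_w=W(V1)$. Taking $\chi=0$ also proves boundedness for $\|\cdot\|_t$ and $\|\cdot\|_r$.

(b) Let $\varepsilon=d_n(W,W')$. If $\varepsilon>\ell$, each of $|W(V\varphi)|$ and $|W'(V\varphi)|$ is at most
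$$C_n\ell^{-t}\|\varphi\|_t\le C_n\varepsilon^s\ell^{-r}\|\varphi\|_t.$$
Otherwise use Lemma 6(i), and decompose $\omega_w1_{G_w}$ by Lemma 1. Let $W_{w,P}$ be the graph of $\hat f_w$ over $P$. The modulus of (10) is at most
$$(C\kappa^n\varepsilon)^s\,|Q|^{-1}\sum_{w,P}\omega_{w,P}|P|\big(R\,\ell(P)^{-r}+W_{w,P}(\chi)\big).$$
The terms containing $\chi$ add up to at most $W(V\chi)$. On $G_w$,
$$\omega_w\,d_{G_w}^{-r}\le\omega_w\,d_{E_w}^{-r}+2\omega_w'\,d_{E_w'}^{-r}.$$
So Lemma 1 and (8), applied to both leaves, bound the other terms. Taking $\chi=0$ also proves boundedness on $\mathcal B$.

(c) For the last inequality, repeat the proof of (b) with Lemma 6(ii), taking $\chi=0$ and $R=C_n[\varphi]$. ∎

These estimates treat each word separately. Hence each operator $\varphi\mapsto1_{D_w}g_w\,\varphi\circ F_w$ is also bounded on $\mathcal B$.

## 5. The spectrum: Theorem A(1) and (2)

### The Lasota–Yorke inequality

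Fix $\rho_0\in(\tau,1)$. Since $C_*$ does not depend on the length, we can choose $N\ge n_0$ such that $V=L^N$ satisfies
$$2C_*\max\{\Theta_V(t),\Theta_V(r),\kappa^{Ns}\}\le\theta:=\rho_0^N.\tag{11}$$
If $\rho_0>\tau^*$, we can arrange (11) for all blocks of length $N$.

Let $V_1,\dots,V_k$ be blocks satisfying (11). Put
$$V^{(j)}=V_1\cdots V_j,\qquad Z_k=1+\max_{1\le j\le k}\|V^{(j)}1\|_r.$$
Apply Proposition 7(a) successively to $V_k,\dots,V_1$. At each step, absorb the new multiple of $W(V_j1)$ into $W(\chi)$. On small leaves this gives
$$|W(V^{(k)}\varphi)|\le\|\varphi\|_r\Big(\theta^k\ell^{-r}+C_*\delta^{-r}\sum_{j=1}^k\theta^{k-j}W(V^{(j)}1)\Big).$$
Therefore
$$\|V^{(k)}\varphi\|_r\le C_NZ_k\|\varphi\|_r.\tag{12}$$
The same induction with Proposition 7(b) gains a further factor $\theta$ at each step, and gives
$$[V^{(k)}\varphi]\le C_N\theta^kZ_k[\varphi]+C_{N,k}\|\varphi\|_t.$$

Next, for a single block, Proposition 7(a) gives
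$$\ell^t|W(V\varphi)|\le(\theta/2+C_N\ell^t)\|\varphi\|_t.$$
This is at most $\theta\|\varphi\|_t$ when $\ell$ is below a threshold depending on $N$. On all other leaves, the left side is at most $C_N\|V\varphi\|_r\le C_N\|\varphi\|_r$. Thus
$$\|V^{(k)}\varphi\|_t\le\theta^k\|\varphi\|_t+C_{N,k}\|\varphi\|_r.$$

Use the equivalent norm $\|\varphi\|_*=\|\varphi\|_t+b[\varphi]$, with $b>0$ small depending on $N$ and $k$. We obtain
$$\|V^{(k)}\varphi\|_*\le C_N\theta^kZ_k\|\varphi\|_*+C_{N,k}\|\varphi\|_r,\tag{13}$$
where $C_N$ does not depend on $k$.

### Quasi-compactness

We use Hennion's theorem [H]. Suppose a bounded operator $U$ satisfies $\|U\varphi\|\le\vartheta\|\varphi\|+C|\varphi|$, where $|\cdot|$ is a weaker norm for which the unit ball is totally bounded. Then the essential spectral radius of $U$ is at most $\vartheta$.

Let $\varrho$ be the spectral radius of $V=L^N$. Since $1\in\mathcal B$, we have $\limsup Z_k^{1/k}\le\max(1,\varrho)$. Apply Hennion's theorem to (13), take $k$-th roots, and let $k\to\infty$. This gives
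$$r_{\rm ess}(V)\le\theta\max(1,\varrho).$$

For $\varphi\in\mathcal B_0$ and smooth $\psi$, the numbers $\langle V^k\varphi,\psi\rangle$ are correlations of bounded functions, so they are bounded in $k$. Thus $\sum_kz^{-k-1}\langle V^k\varphi,\psi\rangle$ is holomorphic in $|z|>1$ and is $O((|z|-1)^{-1})$ there.

If $\varrho>1$, then $r_{\rm ess}(V)<\varrho$, so the resolvent has a pole of modulus $\varrho$. This is impossible, because $\mathcal B_0$ is dense and test functions separate points of $\mathcal B$. Hence $\varrho\le1$ and $r_{\rm ess}(V)\le\theta$. For the same reason, poles on the unit circle are simple, so $V$ is power bounded. Since $c_n(1,1)=m(X)$, we have $\varrho=1$.

The identity $(L^n)^N=V^n$ transfers these bounds to every $L^n$ with $n\ge n_0$. Letting $\rho_0\downarrow\tau$ gives $r_{\rm ess}(L^n)\le\tau^n$. We also know now that $Z_k$ is bounded. So (12), and iteration of (13) with one large $k$, give for every $\rho_1>\tau$
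$$\|L^n\varphi\|_r\le C\|\varphi\|_r,\qquad\|L^n\varphi\|\le C_{\rho_1}\big(\rho_1^n\|\varphi\|+\|\varphi\|_r\big)\qquad(n\ge n_0).\tag{14}$$
The first inequality holds for all bounded Borel $\varphi$.

Given $\rho\in(\tau,1)$, decrease it slightly if necessary so that $L^{n_0}$ has no spectrum of modulus $\rho^{n_0}$. Let $\Pi$ be the finite-rank spectral projector for the exterior of that circle. It commutes with all $L^n$, $n\ge n_0$. Put
$$J=L^{n_0+1}\big(L^{n_0}|_{\Pi\mathcal B}\big)^{-1}\Pi.$$
Then $J^n=L^n\Pi$ and $\|L^n-J^n\|\le C\rho^n$ for $n\ge n_0$. The nonzero eigenvalues of $J$ are the resonances of modulus greater than $\rho$. This proves (1) and the meromorphic continuation in (2).

### Every resonance is visible

**Lemma 8.** $\Pi(C_c^\infty)=\Pi\mathcal B$.

*Proof.* Write $\Pi=(J|_{\Pi\mathcal B})^{-n}\Pi L^n$ and use (14) with $\rho_1<\rho$. This gives
$$\|\Pi\varphi\|\le C(\rho_1/\rho)^n\|\varphi\|+C_n\|\varphi\|_r.$$
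So $\Pi$ is continuous for $\|\cdot\|_r$ on bounded subsets of $\mathcal B$.

Choose finitely many smooth vector fields, compactly supported in $\Omega$, that span $TM$ near $X$. Let $H_v$ be the composition of their flows for times $v=(v_j)$. For $\varphi\in\mathcal B_0$, let $\varphi_\eta$ be the average of $\varphi\circ H_v$ against a smooth probability density supported in $|v|\le\eta$. For small $\eta$, this function is smooth near $X$, because $v\mapsto H_v(z)$ is a submersion. Cut it off to make it an element of $C_c^\infty$. This does not change $L\varphi_\eta$.

The operator $\varphi\mapsto L(\varphi\circ H_v)$ is a $C\eta$-perturbation. By Proposition 7(c), $L^{n_0}\varphi_\eta$ is bounded in $\mathcal B$ and tends to $L^{n_0}\varphi$ in $\|\cdot\|_r$. Apply $\Pi$ and invert $J$ on $\Pi\mathcal B$ to get $\Pi\varphi_\eta\to\Pi\varphi$. Thus $\Pi(C_c^\infty)$ is dense in the finite-dimensional space $\Pi\mathcal B$. ∎

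Given a resonance, choose a smooth function that projects to a corresponding eigenvector. Choose a test function that does not annihilate this eigenvector. Their correlation series has the required pole. This completes (2).

## 6. Physical measures: Theorem A(3) and (4)

Take $\rho$ so close to $1$ that $\mathcal E=\Pi\mathcal B$ carries only resonances of modulus one. By power boundedness, $J$ is diagonalizable on $\mathcal E$. For $\psi,\phi,\chi\in C^\alpha$ and $j,k\ge n_0$,
$$\int_X\psi\cdot\phi\circ T^j\cdot\chi\circ T^{j+k}\,dm=\begin{cases}\langle L^j(\phi L^k\chi),\psi\rangle&\text{in case (U)},\\ \langle L^k(\phi L^j\psi),\chi\rangle&\text{in case (S)}.\end{cases}\tag{15}$$

**Step 1: the partition.** Choose $n_k\to\infty$ with $J^{n_k}\to I$ on $\mathcal E$. For smooth $\phi$, the functions $\phi\circ T^{n_k}$ converge weak-$*$ in $L^\infty(X,m)$ to a function $\phi^\sharp$. Here $\int\psi\phi^\sharp\,dm$ equals $\langle\Pi\phi,\psi\rangle$ in case (U) and $\langle\Pi\psi,\phi\rangle$ in case (S).

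Let $\mathcal I$ be the space of all $\phi^\sharp$, viewed as functionals of $\psi$. By Lemmas 4(2) and 8:

* In case (U), $\mathcal I$ consists of the functionals $\langle e,\psi\rangle$ with $e\in\mathcal E$, and $\mathcal I\cong\mathcal E$.
* In case (S), $\mathcal I$ consists of the functionals $e(\Pi\psi)$ with $e\in\mathcal E^*$, and $\mathcal I\cong\mathcal E^*$.

Since $T$ is nonsingular, composition with $T$ is weak-$*$ continuous. It acts on $\mathcal I$ as $J$ or its transpose, so it is invertible there.

In (15), take the two times to be $n_k$ and $n_l$. Let $l\to\infty$ and then $k\to\infty$. We get
$$\int_X\psi\,\phi^\sharp\chi^\sharp\,dm=\langle\Pi(\phi\,\Pi\chi),\psi\rangle\quad\text{or}\quad\langle\Pi(\phi\,\Pi\psi),\chi\rangle,$$
according to the case. Hence $\phi^\sharp\chi^\sharp\in\mathcal I$.

So $\mathcal I$ is a finite-dimensional subalgebra of $L^\infty$ containing $1$. Each of its elements satisfies a polynomial equation. It therefore takes finitely many values, and the indicators of its level sets belong to $\mathcal I$. Thus $\mathcal I$ is spanned by the indicators of a partition $X_1,\dots,X_q$. Composition with $T$ is an automorphism of $\mathcal I$, so it permutes these indicators. This identifies the resonances of modulus one and shows that $J^p=I$ on $\mathcal E$.

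Consequently $L^{pn}=\Pi+O(\rho^{pn})$. The images under $T^{pn}$ of normalized volume on $X_i$ converge weakly to a probability $\mu_i$. For every continuous $\phi$, the functions $\phi\circ T^{pn}$ converge weak-$*$ to $\phi^\sharp=\sum_i\mu_i(\phi)1_{X_i}$.

**Step 2: generic points.** For real smooth $\phi$, formula (15) gives
$$\int_X\phi\circ T^{pj}\cdot\phi\circ T^{p(j+k)}\,dm=\int_X(\phi^\sharp)^2dm+O(\rho^j+\rho^k).$$
Letting $k\to\infty$ gives $\int\phi\circ T^{pj}\cdot\phi^\sharp\,dm=\int(\phi^\sharp)^2dm+O(\rho^j)$. Hence
$$\Big\|\frac1n\sum_{j<n}\phi\circ T^{pj}-\phi^\sharp\Big\|_{L^2(m)}^2=O(1/n).$$
The averages converge almost everywhere along squares, and by boundedness along all integers. A countable dense set of observables shows that almost every point of $X_i$ is generic for $\mu_i$.

**Step 3: the singularities have no mass.** Let $S_k$ be the union of the boundaries of the itinerary domains of $T^k$. Let $U_\sigma$ be the open $\sigma$-neighbourhood of $S_1$. We claim that
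$$m(T^{-n}U_\sigma)\le C\sigma^{\min(r,1-r)}\qquad(n\ge n_0).\tag{16}$$

In case (U), Lemma 2 gives $\|1_{U_\sigma}\|_r\le C\sigma^r$. Apply (14) and Lemma 4(2).

In case (S), $T$ maps $U_\sigma\cap O_i$ into the $C\sigma$-neighbourhood of $\partial D_i$. By Lemma 2, each horizontal slice of that neighbourhood is covered by $C\sigma^{1-a}$ dyadic cubes of side comparable to $\sigma$. By (14), the nonnegative function $L^{n+1}1$ has integral at most $C\sigma^{a-r}$ on each cube. Integrating over slices proves (16).

If a point is within $\sigma$ of $S_k$, one of its iterates at times $0,\dots,k-1$ lies in $U_{C_k\sigma}$. So (16), with a constant $C_k$, holds for the open $\sigma$-neighbourhood of $S_k$. The bound passes to weak limits, and $\mu_i(S_k)=0$.

**Step 4: invariance and mixing.** Choose real smooth $\psi_i$ with $\int_{X_l}\psi_i\,dm=\delta_{il}$. Then $T^{pj}_*(\psi_i\,m|_X)\to\mu_i$. By Step 3, applied to the limits of the positive and negative parts, this convergence also holds against bounded functions that are continuous off some $S_k$. In particular, $\mu_i$ is $T^p$-invariant.

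Passing to the limit in (15) gives
$$\mu_i(\phi\cdot\chi\circ T^k)=\langle\Pi(\phi L^k\chi),\psi_i\rangle\quad\text{or}\quad\langle L^k(\phi\,\Pi\psi_i),\chi\rangle.$$
Part (1) now gives the meromorphic continuation. Along multiples of $p$, this expression converges exponentially to $\int\psi_i\phi^\sharp\chi^\sharp\,dm=\mu_i(\phi)\mu_i(\chi)$.

**Step 5: the central limit theorem.** We use the Nagaev–Guivarc'h argument. Let $q=1$, and let $\phi\in C^\alpha$ be real with $\mu_1(\phi)=0$. For $|w|=n_0$, let $\phi_w$ be a $C^\alpha$ extension from $D_w$ of $\sum_{j<n_0}\phi\circ T^j$ in case (U), and of its composition with $F_w$ in case (S). The operators
$$V_\xi\varphi=\sum_we^{i\xi\phi_w}1_{D_w}g_w\,\varphi\circ F_w$$
depend analytically on $\xi$, by Lemma 4(1) and the remark after Proposition 7. The only eigenvalue of $V_0$ of modulus one is $1$, and it is simple.

By Step 4, the characteristic function of $\sum_{j<n_0k}\phi\circ T^j$ under $\mu_1$ is $\langle\Pi V_\xi^k1,\psi_1\rangle$ or $\langle V_\xi^k\Pi\psi_1,1\rangle$. For complex $\xi$ near zero it therefore equals $b(\xi)\zeta(\xi)^k+O(\vartheta^k)$. Here $\vartheta<1$, and $b,\zeta$ are analytic with $b(0)=\zeta(0)=1$. The mean is zero, so $\zeta'(0)=0$. Replacing $\xi$ by $\xi/\sqrt{n_0k}$ gives a Gaussian limit. This proves Theorem A. ∎

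## 7. Stability: Theorem B

We use the theorem of Keller and Liverani [KL] in the following form. Suppose operators $U_\varepsilon$ on $\mathcal B$ satisfy, uniformly in $\varepsilon\geq0$ and with $\vartheta<1<\Gamma$,
$$\|U_\varepsilon^k\varphi\|_r\le C\Gamma^k\|\varphi\|_r,\qquad\|U_\varepsilon^k\varphi\|\le C\vartheta^k\|\varphi\|+C\Gamma^k\|\varphi\|_r,$$
and $\|(U_\varepsilon-U_0)\varphi\|_r\le C\varepsilon^s\|\varphi\|$. The compactness hypothesis is supplied by Lemma 4(3). Let $\varrho\in(\vartheta,1)$, and assume $U_0$ has no spectrum of modulus $\varrho$. Then:

* The eigenvalues of $U_\varepsilon$ of modulus greater than $\varrho$ converge with multiplicity to those of $U_0$.
* The projector of each cluster converges, as an operator from $\|\cdot\|$ to $\|\cdot\|_r$, at rate $O(\varepsilon^{s\eta})$, where $\eta=\log(\varrho/\vartheta)/\log(\Gamma/\vartheta)$.
* The remaining spectral part of $U_\varepsilon^k$ is $O(\varrho^k)$, uniformly in small $\varepsilon$.

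Fix $\tau^*<\rho_0<\rho_1<\rho$ and $\Gamma>1$. Choose $N$ so that (11) holds for all blocks of length $N$. By Theorem A, $Z=2+\sup_j\|L^{Nj}1\|_r$ is finite. With $C_N$ as in (12) and (13), choose $k$ such that
$$C_NZ\le\min(\Gamma,\rho_1/\rho_0)^{Nk}.$$
By Proposition 7(c), for small $\varepsilon$ we have $Z_k\le Z$ for every sequence of $Nk$ perturbations.

Average (12) and (13) over such sequences, using Fubini on each leaf. Then iterate, treating the leftover block by Proposition 7(c). For all $n\ge n_0$ this gives
$$\|L_\varepsilon^n\varphi\|_r\le C\Gamma^n\|\varphi\|_r,\qquad\|L_\varepsilon^n\varphi\|\le C\rho_1^n\|\varphi\|+C\Gamma^n\|\varphi\|_r.$$
Proposition 7(c) also supplies the closeness hypothesis. So [KL] applies to $U_\varepsilon=L_\varepsilon^n$ for each fixed $n\ge n_0$.

Define $J_\varepsilon$ from $L_\varepsilon^{n_0}$ and $L_\varepsilon^{n_0+1}$ as in Section 5. It has the same rank as $J$, and $\|L_\varepsilon^n-J_\varepsilon^n\|\le C\rho^n$.

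Consider any limit, as $\varepsilon\to0$, of the multiset of nonzero eigenvalues of $J_\varepsilon$. For every $n\ge n_0$, its $n$-th powers agree with those of the nonzero eigenvalues of $J$. For a large prime $n$, the map $z\mapsto z^n$ is injective on the union of the two multisets. Hence the multisets coincide.

If $q=1$, the perturbed operator has a simple dominant eigenvalue. Let $\Pi_\varepsilon$ be its projector. Then $\mu_\varepsilon(\phi)$ equals $\langle\Pi_\varepsilon\phi,1\rangle$ in case (U), or $\langle\Pi_\varepsilon1,\phi\rangle$ in case (S), divided by $\langle\Pi_\varepsilon1,1\rangle$. The denominator tends to $m(X)$. Lemma 4(2) and the convergence of projectors give the bound $C\varepsilon^{s\eta}\|\phi\|_{C^\alpha}$. Taking $\Gamma$ and $\varrho$ close to $1$ makes $\eta$ as close to $1$ as we wish. ∎

## 8. Sharpness: Theorem C

Write $e(x)=e^{2\pi ix}$. In both examples, a wave evolved forward for $k$ steps and a wave evolved backward for $k$ steps have opposite frequencies along a discontinuity. Their interaction contributes a term of size about $\lambda^{-k}$ at time $2k$.

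We use an elementary criterion. Related arguments give natural boundaries for susceptibility functions in [BMS].

**Lemma 9.** *Let $(a_k)$ be a bounded sequence that does not tend to zero. Suppose that for every $l$ and $\epsilon>0$ it has infinitely many runs of $l$ consecutive terms of modulus less than $\epsilon$. Then $\sum a_kz^k$ is not meromorphic in any centred disc of radius greater than one.*

*Proof.* Otherwise its poles on the unit circle are simple, by boundedness. Thus $a_k=\sum_{j=1}^lb_j\zeta_j^k+o(1)$, with distinct $\zeta_j$ of modulus one. Inverting the Vandermonde matrix along the runs shows that all $b_j$ vanish. Then $a_k\to0$, a contradiction. ∎

### The volume-preserving example

Let $\mathsf A\in SL_2(\mathbb Z)$ have eigenvalues $\lambda^{\pm1}$, and put $b_k=\lambda^k+\lambda^{-k}\in\mathbb Z$. Then
$$\mathsf A^k+\mathsf A^{-k}=b_kI,\qquad b_{k+1}=b_1b_k-b_{k-1}.$$
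Since $\lambda$ is irrational, $|jb_k+j'b_{k+1}|\to\infty$ for every nonzero integer pair $(j,j')$. So the image of any interval under $c\mapsto(cb_k,cb_{k+1})$ equidistributes in $\mathbb T^2$ as $k\to\infty$. By Baire's theorem, we can fix $c\in(0,1)$ for which the sequence $(cb_k,cb_{k+1})$ is dense in $\mathbb T^2$. By the recurrence, $e(cb_k)-1$ satisfies the hypotheses of Lemma 9.

Let $\xi=(1,-1,0)^\top$, $\zeta=(1,1,-2)^\top$ and $\mathbf 1=(1,1,1)^\top$. These vectors are orthogonal. For $j\in\{0,1\}$, the matrix
$$\mathsf P_j=(1-\eta)I+\frac\eta3\mathbf 1\mathbf 1^\top+\frac{\eta j}6\,\xi\zeta^\top$$
is doubly stochastic, and
$$\mathsf P_j\xi=(1-\eta)\xi,\qquad\mathsf P_j\zeta=(1-\eta)\zeta+\eta j\,\xi.\tag{17}$$

Choose an integer $N\ge\lambda$ such that both matrices $N\mathsf P_j$ are integral. Choose maps $\pi_{j,i}:\{0,\dots,N-1\}\to\{1,2,3\}$ that take each value $i'$ exactly $N\mathsf P_j(i,i')$ times. With $j(x)=1_{(0,c)}(x_1)$, define a map of $\mathbb T^2\times\mathbb T\times\{1,2,3\}$ by
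$$T(x,y,i)=\big(\mathsf Ax,\ Ny,\ \pi_{j(x),i}(\lfloor Ny\rfloor)\big).$$

Cut along $x_1\in\{0,c\}$ and $y\in\frac1{2N}\mathbb Z$. Use a flat metric in which the eigendirections are orthogonal. For narrow cones, the cuts are unions of walls and the rates are arbitrarily close to $\lambda^{\pm1}$. The singularities of $T^n$ lie in finitely many planes with $n+1$ directions. So $K_n\le n+1$.

The map preserves volume because the matrices are doubly stochastic. For fixed $x$ and uniform $y$, the index $i$ evolves as a Markov chain with matrices $\mathsf P_{j(\mathsf A^kx)}$. By (17), their products tend to $\frac13\mathbf 1\mathbf 1^\top$, uniformly in $x$. A density that is constant in $y$ on $N$-adic intervals becomes independent of $y$ after finitely many steps. Since such densities are dense and $\mathsf A$ is mixing, $T$ is mixing.

Normalize the volume, and take $\psi=e(x_1)\xi_i$ and $\phi=e(x_1)\zeta_i$. For $n\ge1$, formula (17) gives
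$$\begin{aligned}c_n&=\frac13\int e\big(x_1+(\mathsf A^nx)_1\big)\,\xi^\top\mathsf P_{j(x)}\cdots\mathsf P_{j(\mathsf A^{n-1}x)}\,\zeta\,dx\\&=\frac{2\eta}3(1-\eta)^{n-1}\sum_{k=0}^{n-1}\int e\big((\mathsf A^{-k}x+\mathsf A^{n-k}x)_1\big)\,j(x)\,dx.\end{aligned}$$
The coefficient of $x_2$ in the phase is $(\mathsf A^{n-k})_{12}-(\mathsf A^k)_{12}$. Since $(\mathsf A^k)_{12}$ is a fixed nonzero multiple of $\lambda^k-\lambda^{-k}$, this coefficient vanishes only when $n=2k$. Hence $c_n=0$ for odd $n$, and
$$c_{2k}=\frac{2\eta}3(1-\eta)^{2k-1}\,\frac{e(cb_k)-1}{2\pi i\,b_k}.$$
Apply Lemma 9 to $a_k=\lambda^k(1-\eta)^{-2k}c_{2k}$. This proves part (1).

### The surface example

Choose $c\in(0,1/4)$ such that $(N^kc)$ is dense modulo one. In the unit square, with coordinates $(u,v)$, let
$$R=\{0<u-v<c,\ \ 1/4<u+v<1/2\}\subset(0,1/2)^2.$$
Let $E$ exchange $R$ and $R+(1/2,1/2)$ by translation and fix all other points. On two unit squares $M_1,M_2$, define $T$ as follows, where $j=0,\dots,N-1$.

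* On the strip $j<(N+1)u<j+1$ of $M_1$, put $T(u,v)=((N+1)u-j,\ (v+j)/N)\in M_1$.
* On the strip $j<Nu<j+1$ of $M_2$, put $T(u,v)=(Nu-j,\ (v+j)/(N+1))\in M_2$.
* On the last strip of $M_1$, put $(u',v')=E((N+1)u-N,v)$ and $T(u,v)=(u',(v'+N)/(N+1))\in M_2$.

This map is bijective almost everywhere and has weakest rates $N^{\pm1}$. Inside the squares, the discontinuities of its inverse are horizontal or slanted, so they are transverse to the vertical stable direction.

Let $\psi=e(-v)1_{M_1}$ and $\phi=e(u)1_{M_2}$. After $k$ steps, the density $\psi$ has become $(N/(N+1))^ke(-N^kv)$ on $M_1$. On $M_2$ we have $\phi\circ T^l=e(N^lu)$.

The function $e(N^lu-N^kv)$ has integral zero on the square. Since $N$ is odd, it has equal integrals on the two exchanged rectangles, and $E$ changes the sign of $e(N^lu)$ on both. Summing over the time $k$ of passage from $M_1$ to $M_2$ gives
$$c_n=-4\sum_{k+l=n-1}\frac{N^k}{(N+1)^{k+1}}\int_Re(N^lu-N^kv)\,du\,dv.$$
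In the coordinates $u-v$ and $u+v$, the frequencies are $(N^l+N^k)/2$ and $(N^l-N^k)/2$. For $k\ne l$ the integral is therefore $O(N^{-2\max(k,l)})$. Evaluating the term $k=l$ gives
$$c_{2k+1}=\frac{1-e(N^kc)}{4\pi i\,(N+1)^{k+1}}+O(N^{-2k}).$$
Lemma 9 applies to $a_k=(N+1)^kc_{2k+1}$. So the odd part of $\sum c_nz^n$, and hence the series itself, is not meromorphic in any centred disc of radius greater than $\sqrt{N+1}$. ∎
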